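# The Friedlander–Milnor conjecture over $\overline{\mathbb F_p(t)}$ and rigidity for local rings of curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Friedlander's isomorphism conjecture for every linear algebraic group over the algebraic closure of $\mathbb F_p(t)$, in all degrees. We also prove the unstable rigidity conjecture for henselian local rings of curves over $\overline{\mathbb F}_p$. Both follow from a computation of the mod $\ell$ homology of $G(\overline{\mathbb F}_p[U])$, for $U$ a smooth affine curve, below the dimension of its building. The main tool is a Lefschetz theorem for moduli of shtukas.

## 1. Introduction

Throughout, $k=\overline{\mathbb F}_p$, $\ell\ne p$ is a prime, and (co)homology has coefficients in $\Lambda=\mathbb Z/\ell$ unless indicated otherwise.

Knudson [K1] studies $SL_n$ over local rings of curves and computes a second continuous cohomology group of the completions. The central problem about these groups concerns their discrete homology in all degrees. It is expressed by two linked conjectures.

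**Isomorphism conjecture** (Friedlander–Milnor [FM], [Mi]). *For a linear algebraic group $G$ over an algebraically closed field $\Omega$ of characteristic different from $\ell$, the map $H^*_{\text{ét}}(BG)\to H^*(G(\Omega))$ is an isomorphism.*

**Rigidity conjecture** (see [K2]). *If $\mathcal O^h$ is the henselization of a smooth curve over $\Omega$ at a closed point and $G$ is reductive, then $H_*(G(\Omega))\to H_*(G(\mathcal O^h))$ is an isomorphism.*

### Previous results

- Friedlander and Mislin [FM] proved the isomorphism conjecture for $\Omega=\overline{\mathbb F}_p$, where $G(\Omega)$ is a union of finite groups.
- It holds for solvable groups; see Milnor [Mi] for Lie groups.
- Suslin [S] proved it for the stable general linear group. Stable rigidity is due to Suslin, Gabber and Gillet–Thomason. With homological stability, both conjectures follow for $H_i(GL_n)$ with $i\le n$.
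- Knudson [K2] proved rigidity for $H_i(GL_n)$ with $i\le3$, and deduced the isomorphism conjecture in those degrees in positive characteristic.
- Morel [Mo] announced an approach, including cases of small rank, through $\mathbb A^1$-homotopy theory. It depends on a weak homotopy invariance property for which, to my knowledge, no complete proof has appeared.

To my knowledge, the isomorphism conjecture has not been established in all degrees over any field other than $\overline{\mathbb F}_p$, nor the rigidity conjecture over any field, even for $SL_2$.

### New results

**Theorem A.** *The isomorphism conjecture holds for every linear algebraic group over $\Omega=\overline{\mathbb F_p(t)}$ and every $\ell\ne p$.*

**Theorem B.** *Let $G$ be connected reductive over $k$, and let $x$ be a closed point of a smooth curve $X$ over $k$. Then $H_*(G(k))\to H_*(G(\mathcal O^h_{X,x}))$ is an isomorphism.*

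Now let $X$ be a smooth connected projective curve of genus $g$ over $k$. Let $S$ be a nonempty finite set of closed points, and put $U=X\smallsetminus S$. Let $\mathcal G_U$ be the ind-algebraic group $R\mapsto G(R\otimes k[U])$.

**Theorem C.** *Let $G$ be simply connected and almost simple of rank $r$.*

1. *The map $H_i(G(k[U]))\to H_i(B\mathcal G_U)$ from discrete to étale homology is bijective for $i<r|S|$ and surjective for $i=r|S|$.*
2. *With $b=2g+|S|-1$, one has $H_*(B\mathcal G_U)\cong H_*\big(\operatorname{Map}(\bigvee_bS^1,BG(\mathbb C))\big)$.*

For example, in degrees below $(n-1)|S|$ the Poincaré series of the discrete group $SL_n(k[U])$ is
$$\prod_{j=2}^n\frac{(1+t^{2j-1})^b}{1-t^{2j}}.$$
The number $r|S|$ is the dimension of the building. It is the degree in which cusp forms contribute to rational cohomology [Ha].

The isomorphism conjecture in characteristic zero, or in transcendence degree at least two, is not proved here.

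### Method

As in Quillen's work and [FM], we use the Lang map. It is not surjective on $\mathcal G_U$, and moduli of shtukas measure the failure. We show that the extra strata matter only in high degree.

The reason is positivity of the determinant line bundle, in the spirit of the affineness of Igusa varieties used by Caraiani and Scholze [CS]. Moduli of shtukas are not proper. Instead of compactifying them, we embed a torsor over them in an affine cone (§3) and prove vanishing on that cone (§4). A comparison map (§5) transfers enough of this vanishing to prove Theorem C(1) in §6.

## 2. Notation

### Homology

All functors are derived, all colimits are homotopy colimits, and $H_i=H^{-i}$. We fix $\mu_\ell\cong\Lambda$ and use the six operations on algebraic stacks [LZ].

For a prestack $\mathcal X$ on finitely generated $k$-algebras, put
$$C_*(\mathcal X)=\operatorname*{colim}_{V\to\mathcal X}R\Gamma_c(V,\omega_V),$$
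where $V$ is affine of finite type and $\omega$ is the dualizing complex (see [GL, §2.3]). This functor commutes with colimits and satisfies the Künneth formula and fppf descent. It gives $R\Gamma_c(\mathcal X,\omega)$ for an algebraic stack locally of finite type, and ordinary homology for a discrete groupoid. Replacing $\omega$ by $\omega\otimes\mathcal L$ defines $C_*(\mathcal X,\mathcal L)$ for a lisse complex $\mathcal L$.

### Loop groups

Until §8, $G,X,S$ are as in Theorem C. Put $\mathbb K_R=\prod_{v\in S}R((t_v))$ and $L(R)=G(\mathbb K_R)$. Let $I\subset L$ be the product of the standard Iwahori subgroups, with pro-unipotent radical $I^+$.

The Weyl group $W$ of $L$ is a product of affine Weyl groups. Its set of simple reflections is $\Sigma=\bigsqcup_{v\in S}\Sigma_v$, with $|\Sigma_v|=r+1$. Write $|w|$ for the length of $w$, and $\operatorname{supp}w$ for the set of letters in a reduced expression.

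For $J\subset\Sigma$, put $J_v=J\cap\Sigma_v$ and $P_J=IW_JI$. Call $J$ *spherical* if $J_v\neq\Sigma_v$ for all $v$. The flag variety $Fl=L/I$ has cells $j_w:Fl_w\to Fl$. The letter $\Theta$ denotes a finite Bruhat-closed subset of $W$, and $Fl_\Theta$ is the corresponding projective union of cells.

Let $\mathbf Y$ be the scheme of $G$-bundles on $X$ trivialized on the formal neighbourhood of $S$. It is reduced, $L$ acts on it, and the stabilizer of the trivial bundle is $\mathcal G_U$. Put
$$Y_J=P_J\backslash\mathbf Y,\qquad \mathcal Y=Y_\emptyset .$$
For spherical $J$, this is a smooth algebraic stack of parahoric bundles.

The uniformization theorem ([DS], [He, Theorem 1]) says that a family of parahoric bundles becomes trivial away from any chosen point of $X$ after a flat cover of the base. Hence
$$Y_J=B\mathcal G_J,\quad\text{where }\mathcal G_J=\mathcal G_U\cap P_J,\qquad\text{if $J$ is not spherical.}\tag{2.1}$$

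### Shtukas

Choose $q_0$ larger than the Coxeter number of $G$, such that $X$, the points of $S$, the $t_v$, and a splitting of $G$ are defined over $\mathbb F_{q_0}$. Let $q$ be a power of $q_0$, and let $F$ be the $q$-Frobenius $k$-morphism. The group $P_J$ acts on
$$\{(h,y)\in P_J\times\mathbf Y: Fy=hy\}\qquad\text{by}\qquad g(h,y)=(F(g)hg^{-1},gy).$$
Let $Y_J^{(q)}$ be the quotient by $P_J$, and $\operatorname{Sht}_q(J)$ the quotient by $I$. Thus
$$\operatorname{Sht}_q(J)=\mathcal Y\times_{Y_J}Y_J^{(q)}.$$
Define $\operatorname{Sht}_\Theta$ and $\operatorname{Sht}_w$ in the same way, requiring $h\in I\Theta I$ or $h\in IwI$ and dividing by $I$. An $I$-equivariant complex on $Fl_\Theta$ pulls back to $\operatorname{Sht}_\Theta$ along $(h,y)\mapsto hI$; we keep the same name for it.

We recall two standard facts.

**(F1)** *If $J$ is spherical, $Y_J^{(q)}$ is the discrete groupoid $Y_J(\mathbb F_q)$. Consequently $\operatorname{Sht}_q(J)$ is a disjoint union of stacks $[(I\backslash P_J)/\Delta]$, with $\Delta\subset P_J(\mathbb F_q)$ finite.*

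This is Lang's theorem for $P_J$.

**(F2)** *$\operatorname{Sht}_\Theta$ is a Deligne–Mumford stack locally of finite type. Its dualizing complex is the pullback of $\omega_{Fl_\Theta}$, and $\dim\operatorname{Sht}_w=|w|$.*

Indeed, stabilizers have zero Lie algebra because $dF=0$. Let $I_m$ be a normal congruence subgroup acting trivially on $Fl_\Theta$. The natural $I/I_m$-torsor over $\operatorname{Sht}_\Theta$ is the equalizer of the two maps
$$(I_m\backslash\mathbf Y)\times Fl_\Theta\rightrightarrows\mathcal Y,\qquad (y,h)\mapsto y,\quad (y,h)\mapsto h^{-1}Fy.$$
In the variable $y$, the first is smooth and the second has zero differential. So the torsor is smooth over $Fl_\Theta$ of relative dimension $\dim I/I_m$.

## 3. An affine cone

Fix an embedding $G\subset SL_n$ over $\mathbb F_{q_0}$. We recall the Sato Grassmannian and the determinant central extension; see [SW], [BL], [F].

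Choose a topological basis $(e_i)_{i\in\mathbb Z}$ of $\mathbb K^n$, with $e_i\to0$ as $i\to+\infty$. Consider subsets $\sigma\subset\mathbb Z$ containing all $i\ll0$ and no $i\gg0$. The Sato Grassmannian is covered by affine charts indexed by these subsets. An $R$-point of the chart $\sigma$ is a submodule $M\subset\mathbb K_R^n$ with a basis
$$m_i=e_i+\sum_{j\notin\sigma}a_{ij}e_j\qquad(i\in\sigma).\tag{3.1}$$
The Plücker coordinates $z_\sigma$ embed the Grassmannian as a closed subscheme of the projective space of $\mathbf V=\operatorname{Spec}k[z_\sigma]_\sigma$. The chart $\sigma$ is the locus $z_\sigma\ne0$, and each $a_{ij}$ has the form $\pm z_{\sigma'}/z_\sigma$.

The determinant extension $1\to\mathbb G_m\to\hat L\to L\to1$ acts linearly on $\mathbf V$, with $\mathbb G_m$ acting by scalars. Hats denote preimages in $\hat L$. We have $\hat I=I\times\mathbb G_m$. Let $\tau$ be the dimension of the torus $\hat I/I^+$.

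Sending a bundle to the sections over $U$ of its associated vector bundle embeds $\mathbf Y$ as a closed subscheme of the Grassmannian. For $GL_n$ this is the Krichever correspondence, and the image is defined by $k[U]M\subset M$. For $G$, realize the affine variety $GL_n/G$ as the closed orbit of a vector in a representation. A compatible reduction to $G$ exists exactly when that vector extends to a global section of the associated bundle. This is again a closed condition.

Let $Z\subset\mathbf V$ be the reduced closed cone over $\mathbf Y$, and let $Z^\circ=Z\smallsetminus\{0\}$. Then $Z$ is affine, and $\pi:Z^\circ\to\mathcal Y$ is an $\hat I$-torsor.

For a reduced scheme $H$ mapping to $\hat L$, put
$$Z_H=\{(h,z)\in H\times Z:Fz=hz\}.$$
This is affine over $H$ and has a zero section. Write $Z_w$ when $H=H_w:=\hat Iw\hat I$, and $Z_\Theta$ when $H=\hat I\Theta\hat I$. Removing the zero section gives
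$$Z_\Theta\xleftarrow{\ \iota\ }Z_\Theta^\circ\xrightarrow{\ \pi\ }\operatorname{Sht}_\Theta ,$$
where $\iota$ is an open immersion and $\pi$ is the pullback of the torsor $Z^\circ\to\mathcal Y$.

**Lemma 3.1.** *The map $\delta=(\iota,\pi):Z^\circ_\Theta\to Z_\Theta\times\operatorname{Sht}_\Theta$ is proper.*

*Proof.* It is representable, separated and locally of finite type. It is quasi-compact because $\pi$ is affine. We check the valuative criterion.

Let $\mathcal O$ be a valuation ring with algebraically closed fraction field $E$. All $\hat I$-torsors over $\mathcal O$ are trivial. So we are given $(h,z)\in Z_\Theta(\mathcal O)$, $(h',z')\in Z_\Theta^\circ(\mathcal O)$ and $g=(g_0,c)\in I(E)\times E^\times$ with
$$z=gz',\qquad F(g)=hgh'^{-1}.$$
We must show that $g\in\hat I(\mathcal O)$.

Regard $g_0$ as a matrix of power series. Let $\mathcal O'\subset E$ be the $\mathcal O$-module generated by $1$ and all their coefficients. The second equation shows that $a^q\in\mathcal O'$ for every coefficient $a$. If $a,a'$ are coefficients with $a'\in a\mathcal O$, then $aa'\in\mathcal O+a^q\mathcal O$. Hence $\mathcal O'$ is a ring, and therefore a valuation ring.

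We have $g_0\in I(\mathcal O')$. The second equation now shows that $c^{q-1}$ is a unit of $\mathcal O'$. Thus $g\in\hat I(\mathcal O')$ and $z\in Z^\circ(\mathcal O')$.

Choose $\sigma$ with $z_\sigma\in\mathcal O'^{\times}$. The module $M$ attached to $z$ has an $\mathcal O'$-basis (3.1) whose coefficients all lie in $z_\sigma^{-1}\mathcal O$. The module attached to $z'$ comes from a vector bundle on $X_{\mathcal O}$, so finitely many of its elements $m'_j$ generate $\mathbb K_{\mathcal O}^n$ over $\mathbb K_{\mathcal O}$.

Each $g_0m'_j$ is a finite $\mathcal O'$-linear combination of the $m_i$. So there is $b\in\mathcal O'$ such that $b\mathcal O$ contains $1$ and all coefficients of all the $g_0m'_j$. It then contains all coefficients of $g_0$, that is, $\mathcal O'\subset b\mathcal O$. In particular $b^2\in b\mathcal O$. Hence $b\in\mathcal O$ and $\mathcal O'=\mathcal O$. ∎

The next lemma is a form of the Serre–Tate theorem. It also holds along the zero section.

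**Lemma 3.2.**

1. *Let $B$ be a smooth variety and $B_0\subset B$ a smooth divisor. Let $H\to B$ be Zariski-locally trivial with reduced affine fibre, and let $H\to\hat L$ be any map. If $i$ is the inclusion of the preimage of $B_0$ in $Z_H$, the Gysin map $\Lambda[-2]\to i^!\Lambda$ is an isomorphism.*
2. *Let $\beta:Z_\Theta\to Fl_\Theta$ be the projection. For $w\in\Theta$,*
$$R\Gamma(Z_\Theta,\beta^*j_{w*}\Lambda)=R\Gamma(Z_w,\Lambda).$$

*Proof.* (1) The map $Z_H\to H$ is formally étale. Indeed, for a square-zero extension $R\to\bar R$, Frobenius on $Z(R)$ factors through a map $\Phi:Z(\bar R)\to Z(R)$. The unique lift of a solution $\bar z$ is $h^{-1}\Phi(\bar z)$.

Work locally, with $H=\operatorname{Spec}R$ and $B_0=\{s=0\}$. By smoothness there are compatible isomorphisms $R/s^m\cong(R/s)[s]/s^m$.

Let $\operatorname{Spec}A$ be étale over $Z_H$, and put $A_0=A/s$. Both $A/s^m$ and $A_0[s]/s^m$ are formally étale over $R/s^m$ and reduce to $A_0$. The lifting property gives a unique isomorphism between them reducing to the identity. So $A$ and $A_0[s]$ have the same $s$-adic completion.

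Formal glueing for étale cohomology ([BM, §1.3 and §6], extending Fujiwara–Gabber) says the following for arbitrary rings: a ring map that is bijective modulo every $s^m$ induces an isomorphism on torsion cohomology with support in $\{s=0\}$. The Gysin map is cup product with the Kummer class of $s$, so it is compatible with these isomorphisms. The assertion for $A$ therefore follows from the standard one for $A_0[s]$.

(2) Let $B\to Fl_\Theta$ be a Bott–Samelson resolution of the closure of $Fl_w$, and put $H=B\times_{Fl}\hat L$. The complement of $j:Fl_w\to B$ is a strict normal crossings divisor.

Apply (1) successively to the intersections of its components and use Mayer–Vietoris. This shows that the formation of $j_*\Lambda$ commutes with pullback to $Z_H$. Now apply proper base change to $Z_H=B\times_{Fl_\Theta}Z_\Theta$. ∎

## 4. Vanishing on the cone

**Theorem 4.1.** *For every $w\in W$, one has $H^i(Z_w,\Lambda)=0$ for $i>|w|+\tau$.*

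We use the following result of He and Nie [HN, Propositions 2.5 and 2.8 of the arXiv version].

> Every element of $W$ can be carried, by conjugations by simple reflections that never increase length, to an element $ux$ of the following form. There are a point $a$ of the closed base alcove, with stabilizer $W_J$, and a vector $\nu$, such that $u\in W_J$, the element $x$ permutes the simple affine roots in $J$, and $x^m(a)=a+m\nu$ for all $m$. Moreover $|ux|=|u|+|x|$.

*Proof of Theorem 4.1.* Let $e(w)$ be the supremum of the integers $i-\tau$ with $H^i(Z_w)\neq0$. We show $e(w)\le|w|$ by induction on $|w|$.

**Step 1: reduction, following Deligne–Lusztig.** Let $Z_{w_1,w_2}$ be $Z_H$ for the multiplication map $H=H_{w_1}\times H_{w_2}\to\hat L$. Consider
$$Z_{w_1,w_2}\to Z_{w_2,w_1},\qquad(h_1,h_2,z)\mapsto(Fh_2,h_1,h_2z).$$
Applying this construction twice gives Frobenius, so it induces an isomorphism on cohomology. Also $Z_{w_1,w_2}\cong Z_{w_1w_2}\times\hat I$ when lengths add.

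Suppose $|sws|=|w|$ and $sws\ne w$. Then $w$ and $sws$ are, in some order, reduced products $sw'$ and $w's$. Hence $e(sws)=e(w)$.

Suppose instead that $w=sw's$ with $|w|=|w'|+2$. Then $Z_w\times\hat I$ has the cohomology of $Z_{w's,s}$. The locus $h_1h_2\in H_{w'}$ in $Z_{w's,s}$ is isomorphic to $Z_{w'}\times\mathbb A^1\times\hat I$. Its complement is isomorphic to $Z_{w's}\times\mathbb G_m\times\hat I$.

This locus is the preimage of a smooth divisor in the affine space $H_{w's}\times^{\hat I}H_s/\hat I$. By Lemma 3.2(1) there is a Gysin sequence, which gives
$$e(w)\le\max\{e(w')+2,\ e(w's)+1\}\le|w|.$$
It remains to treat $w=ux$ as in the theorem of He and Nie.

**Step 2: a Lang covering.** Write $\hat P=\hat P_J=\hat L_a\ltimes Q$, where $Q$ is the pro-unipotent radical and $\hat L_a$ the standard Levi factor. Choose a representative $\dot x\in\hat L(\mathbb F_q)$. It normalizes $\hat L_a$ and its standard Borel subgroup. We claim that
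$$\lambda:\hat P\to\hat P\dot x\hat P,\qquad g\mapsto F(g)\dot xg^{-1},$$
is a torsor under a profinite group scheme $\Pi$.

The target is $(\hat P\times\hat P)/R$, where $R$ consists of the pairs $(\dot xg\dot x^{-1},g)$ lying in $\hat P\times\hat P$. The map $\lambda$ is an orbit map for the subgroup $\{(Fg,g)\}$.

Let $Q_\rho$ be the Moy–Prasad filtration of $Q$ at $a$, with vector group quotients $\mathfrak q_\rho$. Conjugation by $\dot x$ changes the depth of an affine root group with gradient $\alpha$ by $\pm\alpha(\nu)$, with a fixed sign, and it preserves $\alpha(\nu)$. Factor $Q=Q^+Q^0Q^-$ according to whether the depth is raised, preserved or lowered.

The group $R\cap(Q\times Q)$ corresponds to $g\in Q^+Q^0(\dot x^{-1}Q^-\dot x)$. Its graded piece in $\mathfrak q_\rho\times\mathfrak q_\rho$ is therefore
$$(0\times\mathfrak q_\rho^+)\ \oplus\ \{(\operatorname{Ad}(\dot x)\xi,\xi):\xi\in\mathfrak q_\rho^0\}\ \oplus\ (\mathfrak q^-_\rho\times0).$$
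Modulo this subspace, $\xi\mapsto(F\xi,\xi)$ is $F$ on $\mathfrak q_\rho^+$, is $F-\operatorname{Ad}(\dot x)$ on $\mathfrak q_\rho^0$, and is the identity on $\mathfrak q_\rho^-$. So it is surjective with finite kernel.

On $\hat L_a$ we have the Lang map of $F'=\operatorname{Ad}(\dot x)^{-1}F$, which is surjective with finite fibres because $dF'=0$. By induction on $\rho$, the group $\hat P/Q_\rho$ acts transitively, with finite stabilizers, on $(\hat P\times\hat P)/R(Q_\rho\times Q_\rho)$. The claim follows by passing to the limit. Note that $\Pi(k)\cap Q(k)$ is an open pro-$p$ subgroup of $\Pi(k)$.

**Step 3: Artin vanishing.** Put
$$B=\lambda^{-1}(H_w),\qquad \bar B=I^+\backslash B,\qquad \mathrm{Ig}=\{z\in Z:Fz=\dot xz\}.$$
The scheme $\mathrm{Ig}$ is affine. The map $(g,z)\mapsto(\lambda(g),gz)$ makes $B\times\mathrm{Ig}$ a $\Pi$-torsor over $Z_w$.

The variety $\bar B$ is an $\hat I/I^+$-torsor over a Deligne–Lusztig variety of dimension $|u|$, for the reductive quotient of $P_J$ with Frobenius $F'$. Deligne–Lusztig varieties are affine when $q$ exceeds the Coxeter number [DL, Theorem 9.7]. Hence $\bar B$ is affine.

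Every residue field of $\bar B\times\mathrm{Ig}$ has transcendence degree at most $|w|+\tau$. On $\bar B\times\{0\}$ this holds because $|u|\le|w|$. The complement is a $\Pi$-torsor over $[I^+\backslash Z_w^\circ]$, which is a Deligne–Mumford stack of dimension $|w|+\tau$ by (F2).

Let $\Pi_\ell$ be a Sylow $\ell$-subgroup of $\Pi(k)$. It is finite. It acts freely on $\bar B$, since stabilizers are conjugate into $I^+$. The affine scheme $(\bar B\times\mathrm{Ig})/\Pi_\ell$ is thus a limit of affine $k$-schemes of finite type and dimension at most $|w|+\tau$. By Artin's theorem, its cohomology vanishes above that degree.

The same holds for the $I^+$-torsor $(B\times\mathrm{Ig})/\Pi_\ell$ over it. This last scheme is a limit of finite flat covers of $Z_w$ of degree prime to $\ell$. So $H^*(Z_w)$ injects into its cohomology, and $e(w)\le|w|$. ∎

## 5. A Lefschetz theorem for shtukas

A *coefficient system* will mean a complex on $\mathcal Y$ that is a finite iterated extension of complexes $\Lambda[i]$ with $i\ge0$. The complex
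$$\mathcal P=\pi_*\Lambda[\tau],\qquad \pi:Z^\circ\to\mathcal Y,$$
is one, since $\hat I$ has the cohomology of a $\tau$-dimensional torus. Its top cohomology sheaf gives a map $\mathcal P\to\Lambda$ whose fibre is also a coefficient system.

Fix a coefficient system $\mathcal L$. For an equivariant constructible complex $\mathcal F$ on $Fl_\Theta$, define
$$N(\mathcal F)=R\Gamma\big(Z_\Theta,\iota_!\pi^*(\mathcal F\otimes\mathcal L)\big)[\tau].$$

For any complex $\mathcal H$ on $\operatorname{Sht}_\Theta$, base change and Lemma 3.1 give natural maps
$$R\Gamma_c(\operatorname{Sht}_\Theta,\mathcal H)\to R\Gamma(Z_\Theta,\mathrm{pr}_{1!}\mathrm{pr}_2^*\mathcal H)\to R\Gamma(Z_\Theta,\mathrm{pr}_{1!}\delta_*\delta^*\mathrm{pr}_2^*\mathcal H)=R\Gamma(Z_\Theta,\iota_!\pi^*\mathcal H).$$
Take $\mathcal H=\mathcal F\otimes\mathcal L\otimes\mathcal P$ and compose with $\pi^*\pi_*\Lambda\to\Lambda$. This defines a transformation of exact functors
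$$\kappa:R\Gamma_c(\operatorname{Sht}_\Theta,\mathcal F\otimes\mathcal L\otimes\mathcal P)\to N(\mathcal F).$$

**Lemma 5.1.**

1. *$H^iN(j_{w*}\Lambda)=0$ for $i>|w|$.*
2. *If $J$ is spherical and $W_J\subset\Theta$, then $\kappa$ is an isomorphism for $\mathcal F=\omega_{P_J/I}$.*

*Proof.* By dévissage we may take $\mathcal L=\Lambda$.

(1) Restriction from $R\Gamma(Z_\Theta,\beta^*\mathcal F)$ to the zero section is split surjective, and its fibre is $N(\mathcal F)[-\tau]$. By Lemma 3.2(2), $N(j_{w*}\Lambda)$ is therefore a direct summand of $R\Gamma(Z_w,\Lambda)[\tau]$. Apply Theorem 4.1.

(2) Here $\mathcal F$ is a shifted constant sheaf on $\operatorname{Sht}_q(J)$. By (F1), this stack is a disjoint union of proper stacks $M=[(I\backslash P_J)/\Delta]$.

Each $\pi^{-1}M$ is open in $Z_{W_J}$, and it is closed by Lemma 3.1. As $Z_{W_J}$ is affine, its cohomology commutes with direct sums of sheaves. So $\kappa$ is, up to a shift, the direct sum of the canonical maps
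$$R\Gamma_c(M,\pi_*\Lambda)\to R\Gamma(M,\pi_*\Lambda).$$
Each of these is the norm map from the homotopy orbits to the homotopy fixed points of $\Delta$ on $R\Gamma(I^+\backslash\hat P_J,\Lambda)$. Here $\Delta$ is lifted to $\hat P_J$ as the stabilizer of a point of $Z^\circ$.

A Sylow $\ell$-subgroup of $\Delta$ acts freely on the smooth variety $I^+\backslash\hat P_J$. Its cohomology complex is therefore perfect over $\Lambda[\Delta]$, by [DL, Proposition 3.5] and duality. Hence the norm map is an isomorphism. ∎

### Cubes

Let $K\subset\Sigma$, and let $J\mapsto C(J)$ be a diagram of complexes indexed by the subsets of $K$. Its total cofibre is
$$\operatorname{tcof}_KC=\operatorname{cone}\Big(\operatorname*{colim}_{J\subsetneq K}C(J)\to C(K)\Big).$$
It can be computed one direction at a time.

Put $T=\{v:K_v=\Sigma_v\}$. Define $C^{\rm sph}$ by taking the colimit over $J_v\subsetneq\Sigma_v$ at each $v\in T$, and the total cofibre over $J_v\subset K_v$ at each $v\notin T$. It involves only spherical $J$. The connecting maps at the places of $T$ compose to a natural map
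$$\partial:\operatorname{tcof}_KC\to C^{\rm sph}[|T|].$$
This is an isomorphism if $C(J)=0$ for all nonspherical $J$.

**Theorem 5.2.** *For the cube $C(J)=C_*(\operatorname{Sht}_q(J),\mathcal L\otimes\mathcal P)$, the map $\partial$ is zero on $H_i$ for $i<|K|$.*

*Proof.* Take $\Theta\subset W_K$ containing $W_J$ for all spherical $J\subset K$. Let $\omega_J$ be the dualizing complex of $Fl_{\Theta\cap W_J}$, viewed on $Fl_\Theta$. The cube $J\mapsto\omega_J$ gives a map of complexes
$$\partial:\mathcal R=\operatorname{tcof}_K\omega_\bullet\longrightarrow\mathcal R'=\omega_\bullet^{\rm sph}[|T|].$$
By (F2), the map in the theorem is the filtered colimit over $\Theta$ of the top arrows in the commutative squares
$$\begin{array}{ccc}
R\Gamma_c(\operatorname{Sht}_\Theta,\mathcal R\otimes\mathcal L\otimes\mathcal P)&\longrightarrow&R\Gamma_c(\operatorname{Sht}_\Theta,\mathcal R'\otimes\mathcal L\otimes\mathcal P)\\
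\downarrow\kappa&&\downarrow\kappa\\
N(\mathcal R)&\longrightarrow&N(\mathcal R').
\end{array}$$
The right arrow is an isomorphism by Lemma 5.1(2).

The complex $j_w^!\omega_J$ is $\Lambda[2|w|]$ if $\operatorname{supp}w\subset J$, and zero otherwise. Hence $\mathcal R$ is an iterated extension of the complexes $j_{w*}\Lambda[2|w|]$ with $\operatorname{supp}w=K$. For these, $|w|\ge|K|$. Lemma 5.1(1) gives $H_iN(\mathcal R)=0$ for $i<|K|$. So the top arrow is zero in those degrees. ∎

## 6. Proof of Theorem C(1)

We now let $q$ run through the sequence $q_0^{m!}$. The transition map from $q$ to $q^m$ is
$$(h,y)\mapsto(\mathrm{Nm}_m(h),y),\qquad \mathrm{Nm}_m(h)=F^{m-1}(h)\cdots F(h)h.$$
Write $Y_J^{(\infty)}$ and $\operatorname{Sht}_\infty(J)$ for the colimits. For spherical $J$, (F1) says that $Y_J^{(\infty)}$ is the discrete groupoid $Y_J(k)$. Put
$$\bar D_J=\operatorname{cone}\big(C_*(Y_J^{(\infty)})\to C_*(Y_J)\big),$$
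$$D_J(\mathcal L)=\operatorname{cone}\big(C_*(\operatorname{Sht}_\infty(J),\mathcal L)\to C_*(\mathcal Y,\mathcal L)\big).$$

**Lemma 6.1.** *Let $\mathcal H$ be a connected ind-algebraic group over $\mathbb F_{q_0}$. The colimit of $H_*(\mathcal H)$ along the norm maps is $\Lambda$, in degree zero.*

*Proof.* Take a class of degree $i>0$ at stage $q$. It comes from a closed subscheme $V$ of finite type defined over $\mathbb F_q$. Some power $F^a$ acts trivially on the finite group $H_*(V)$. So it acts trivially on the subcoalgebra $A=\mathrm{Nm}_{a*}H_*(V)$ of $H_*(\mathcal H)$.

On $A$, the transition from $q^a$ to $q^{am}$ is the $m$-th convolution power of the inclusion $A\to H_*(\mathcal H)$. Write that inclusion as $\varepsilon+\eta$, where $\varepsilon$ is the convolution unit. Since $\mathcal H$ is connected, $\eta$ vanishes in degree zero. For $m=\ell^c>i$, the map $(\varepsilon+\eta)^{*m}=\varepsilon+\eta^{*m}$ vanishes in degree $i$. ∎

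**Lemma 6.2.** *If $J$ is not spherical, then $\bar D_J=0$ and $D_J(\mathcal L)=0$.*

*Proof.* First, $\mathcal G_J$ is connected. We follow Drinfeld's argument in [LS]. Let $\gamma\in\mathcal G_J(k)$. The group $G(k(X))$ is generated by root subgroups, so $\gamma$ lies in the identity component of $\mathcal G_{U'}$ for some open $U'\subset U$.

By uniformization at a place where $J_v=\Sigma_v$, the quotient $\mathcal G_{U'}/\mathcal G_J$ is a product of partial affine flag varieties. Their Schubert varieties are simply connected, being images with connected fibres of Bott–Samelson varieties. So the $\pi_0(\mathcal G_J)$-torsor $\mathcal G_{U'}/\mathcal G_J^0\to\mathcal G_{U'}/\mathcal G_J$ is trivial. Thus $\pi_0(\mathcal G_J)\to\pi_0(\mathcal G_{U'})$ is injective, and $\gamma\in\mathcal G_J^0$.

By (2.1), the base point covers $Y_J$. The pullback of $Y_J^{(q)}$ to that point is $\mathcal G_J$, and the transition maps are the norm maps. Lemma 6.1, the Künneth formula and descent show that every base change of $Y_J^{(\infty)}\to Y_J$ is a homology equivalence, also with lisse coefficients from the base. ∎

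**Proposition 6.3.** *For every $K\subset\Sigma$, $H_i(\operatorname{tcof}_KD(\Lambda))=0$ for $i\le|K|$.*

*Proof.* Every $D_J(\Lambda)$ has homology in degrees at least $1$, because every component of $\mathcal Y$ has a $k$-point. This settles $K=\emptyset$.

Let $K\ne\emptyset$. By Lemma 6.2, $\operatorname{tcof}_KD=D^{\rm sph}[|T|]$. We must show that $H_jD^{\rm sph}(\Lambda)=0$ for $j\le|K|-|T|$.

Consider the triangle of cubes $C\to C'\to D$, with coefficients $\mathcal L\otimes\mathcal P$. Here $C(J)$ is the chain complex of $\operatorname{Sht}_\infty(J)$, and $C'$ is the constant cube given by $\mathcal Y$. Since $\operatorname{tcof}_KC'=0$, the map $\partial$ for $C$ is a shift of the connecting map $D^{\rm sph}\to C^{\rm sph}[1]$. Theorem 5.2, in the colimit over $q$, therefore says that
$$H_j(C'^{\,\rm sph})\to H_jD^{\rm sph}(\mathcal L\otimes\mathcal P)\quad\text{is onto for }j\le|K|-|T|.\tag{6.1}$$

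Suppose $j\le|K|-|T|$ is the least degree with $H_jD^{\rm sph}(\Lambda)\ne0$. Then $j\ge1$. By dévissage, $H_{j-1}D^{\rm sph}$ vanishes for every coefficient system. So if $\mathcal L\to\Lambda$ has a coefficient system as fibre, the map
$$H_jD^{\rm sph}(\mathcal L\otimes\mathcal P)\to H_jD^{\rm sph}(\Lambda)\tag{6.2}$$
is onto.

If $K_v\neq\emptyset$ for some $v\notin T$, then $C'^{\,\rm sph}=0$. Now (6.1) and (6.2) give a contradiction.

Otherwise $C'^{\,\rm sph}=C_*(\mathcal Y,\mathcal L\otimes\mathcal P)$. By (6.1) and (6.2), the composite
$$H_j(\mathcal Y,\mathcal L)\to H_j(\mathcal Y,\Lambda)\to H_jD^{\rm sph}(\Lambda)\tag{6.3}$$
is onto for every such $\mathcal L$. Choose a nonzero functional on the target, and let $\alpha\in H^j(\mathcal Y)$ be its pullback. Take
$$\mathcal L=\operatorname{fib}(\alpha:\Lambda\to\Lambda[j]),$$
an extension of $\Lambda$ by $\Lambda[j-1]$. The chosen functional vanishes on the image of (6.3). This is a contradiction. ∎

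**Proposition 6.4.** *For every $K\subset\Sigma$, $H_i(\operatorname{tcof}_K\bar D)=0$ for $i\le|K|$.*

*Proof.* Induct on $|K|$. Suppose the least degree $e$ in which $\operatorname{tcof}_K\bar D$ has homology satisfies $e\le|K|$.

For spherical $J$, the map $\mathcal Y\to Y_J$ is a bundle with fibre $I\backslash P_J$. Its homology sheaves are constant. They have a basis of Schubert classes indexed by $w\in W_J$, in degree $2|w|$, and these bases are compatible with inclusions of subsets $J$. Both $D_J$ and $\bar D_J$ vanish for nonspherical $J$.

The Leray filtration therefore gives a finite filtration of $\operatorname{tcof}_KD(\Lambda)$. Its graded pieces are direct sums of the complexes
$$E_w=\Big(\operatorname*{tcof}_{\operatorname{supp}w\,\subset J\subset K}\bar D_J\Big)[2|w|].$$
The piece for $w=1$ occurs once and equals $\operatorname{tcof}_K\bar D$.

In one direction, the value of a cube at $\{s\}$ is an extension of its cofibre by its value at $\emptyset$. Apply this in each direction $s\in\operatorname{supp}w$. It shows that $E_w[-2|w|]$ is an iterated extension of the complexes $\operatorname{tcof}_{K'}\bar D$ with $K\smallsetminus\operatorname{supp}w\subset K'\subset K$.

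By induction, for $w\ne1$ the homology of $E_w$ begins in degree at least
$$\min\{e,\ |K|-|w|+1\}+2|w|\ \ge\ e+2.$$
Hence $H_e(\operatorname{tcof}_KD(\Lambda))\cong H_e(\operatorname{tcof}_K\bar D)\ne0$. This contradicts Proposition 6.3. ∎

*Proof of Theorem C(1).* Take $K=\Sigma$. By Lemma 6.2 and Proposition 6.4, the cone of
$$\operatorname*{colim}_{J\text{ spherical}}C_*(Y_J(k))\longrightarrow\operatorname*{colim}_{J\text{ spherical}}C_*(Y_J)\tag{6.4}$$
has no homology in degrees at most $|\Sigma|-|S|=r|S|$. We identify (6.4) with $C_*(Y_\Sigma(k))\to C_*(Y_\Sigma)$, which is the map $C_*(BG(k[U]))\to C_*(B\mathcal G_U)$.

On the left, the colimit of the fibres $P_J(k)\backslash L(k)$ is the product of the Bruhat–Tits buildings, which is contractible.

On the right, by descent it suffices to show that $\operatorname{colim}C_*(P_J\backslash L)=\Lambda$. We may treat one place $v$ at a time. The diagram $J\mapsto H_*(P_J\backslash L)$, for $J\subset\Sigma_v$, is a direct sum over the Schubert classes $w$. The summand for $w$ is $\Lambda$ if $|sw|>|w|$ for all $s\in J$, and zero otherwise.

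Every element of an affine Weyl group has some $s$ with $|sw|>|w|$. Each summand is constant in that direction, so its total cofibre vanishes. This proves the claim. ∎

## 7. The homology of $B\mathcal G_U$

This section uses two known theorems.

**Nonabelian Poincaré duality** (Gaitsgory–Lurie [GL, §3.2]). *Over an algebraically closed field of characteristic different from $\ell$,*
$$R\Gamma(\operatorname{Bun}_G,\Lambda)\cong\lim_mR\Gamma(\operatorname{Gr}_{X^m},\Lambda).$$
*Here $\operatorname{Gr}_{X^m}$ is the Beilinson–Drinfeld Grassmannian, and the limit is over nonempty finite sets and surjections.* This is the reduction mod $\ell$ of their statement with $\mathbb Z_\ell$ coefficients.

**Teleman's theorem** [T]. *For a smooth complex affine curve $U$, the inclusion of $\mathcal G_U(\mathbb C)$, with its ind-analytic topology, into the group of continuous maps $U(\mathbb C)\to G(\mathbb C)$ is a homotopy equivalence.*

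Let $\mathcal O$ be the integral closure of the Witt ring of $k$ in an algebraic closure of its fraction field. Identify that algebraic closure with $\mathbb C$. Lift $X$ to a smooth proper curve over $\mathcal O$, and lift $S$ to disjoint sections. Call a prestack $\mathcal X$ over $\mathcal O$ *good* if both maps
$$R\Gamma(\mathcal X_k,\Lambda)\leftarrow R\Gamma(\mathcal X,\Lambda)\to R\Gamma(\mathcal X_{\mathbb C},\Lambda)$$
are isomorphisms.

**Lemma 7.1.** *$B\mathcal G_U$ is good.*

*Proof.* Bounding pole orders writes $\operatorname{Gr}_{X^m}$ as a union of projective $\mathcal O$-schemes. The diagonals and the Iwahori orbits stratify each of them into affine space bundles over configuration spaces of $X$.

The compactly supported direct images of these strata on $\operatorname{Spec}\mathcal O$ are constant, by induction from the smooth proper schemes $X^m$. By proper base change, $\operatorname{Gr}_{X^m}$ is good.

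Smooth base change gives $R\Gamma(\operatorname{Bun}_G)\cong R\Gamma(\operatorname{Bun}_{G,\mathbb C})$. Nonabelian Poincaré duality over $\mathbb C$ therefore implies the same formula over $\mathcal O$. Comparing with the formula over $k$ shows that $\operatorname{Bun}_G$ is good.

Uniformization holds over any base [DS]. So $\operatorname{Bun}_G\to B\mathcal G_U$ is a locally trivial bundle whose fibre is a product of affine Grassmannians. Its cohomology sheaves are constant and commute with base change.

Consider the cohomology of $B\mathcal G_U$ relative to its special or its generic fibre. By the Leray spectral sequence, a nonzero class of least degree would survive in the corresponding relative cohomology of $\operatorname{Bun}_G$. That cohomology is zero. ∎

By Lemma 7.1, the comparison theorem over $\mathbb C$, and Teleman's theorem,
$$H_*(B\mathcal G_U)\cong H_*\big(\operatorname{Map}(U(\mathbb C),BG(\mathbb C))\big).\tag{7.1}$$
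This is natural for morphisms of lifted affine curves. Since $U(\mathbb C)\simeq\bigvee_bS^1$, **Theorem C(2)** follows.

For $SL_n$, evaluation at a point is a fibration over $BSU(n)$ with fibre $SU(n)^b$. Slant products of Chern classes restrict to generators of the cohomology of the fibre. The Leray–Hirsch theorem then gives the series stated in §1.

**Proposition 7.2.** *Let $U_0=U$, and let $U_{m+1}\to U_m$ be the maximal elementary abelian étale $\ell$-cover. The inclusion of constants induces an isomorphism*
$$H_*(BG)\cong\operatorname*{colim}_mH_*(B\mathcal G_{U_m}).$$

*Proof.* By Grothendieck's specialization theorem and Abhyankar's lemma [SGA1, XIII], the tower lifts to $\mathcal O$. Each lift is the complement of disjoint sections in a smooth proper curve, and the complex fibres form the analogous tower. So (7.1) applies compatibly.

It suffices to show that the colimit of the based mapping spaces $\operatorname{Map}_*(U_m(\mathbb C),BG(\mathbb C))$ is $\Lambda$-acyclic. This colimit is simply connected, with homotopy groups
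$$\Big(\operatorname*{colim}_mH^1(U_m(\mathbb C),\mathbb Z)\Big)\otimes\pi_iG(\mathbb C).$$
The transition maps on $H^1$ vanish mod $\ell$. So the first factor is torsion-free and $\ell$-divisible. All the homotopy groups are therefore $\mathbb Z[1/\ell]$-modules, which gives acyclicity. ∎

## 8. Proofs of Theorems A and B

Let $A$ be either $\Omega=\overline{\mathbb F_p(t)}$ or $\mathcal O^h_{X,x}$. We prove that
$$H_*(G(k))\xrightarrow{\ \sim\ }H_*(G(A))\tag{8.1}$$
for every connected reductive group $G$ over $k$.

**Simply connected groups.** By the Künneth formula, we may assume $G$ is almost simple. The ring $A$ is a filtered union of coordinate rings $k[U]$ of smooth connected affine curves, and the number of punctures tends to infinity along this system. Theorem C(1) gives, in every degree,
$$H_*(G(A))\cong\operatorname*{colim}_UH_*(B\mathcal G_U).$$

The map from $H_*(BG)$ to this colimit is injective, since evaluation at a point of $U$ splits it at each stage. As $A$ is strictly henselian, each inclusion $k[U]\to A$ extends to all the rings $k[U_m]$. By Proposition 7.2, the map is also surjective.

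Finally, $H_*(G(k))\cong H_*(BG)$ by [FM], or by Lang's theorem and Lemma 6.1. This proves (8.1).

**Reductive groups.** The group $A^\times/k^\times$ is uniquely $\ell$-divisible, so (8.1) holds for tori. Choose a central isogeny $\tilde G\to G$, with kernel $\mu$, where $\tilde G$ is the product of a simply connected group and a torus.

Let $G'$ be the image of $\tilde G(A)$ in $G(A)$. Since $\mu(A)=\mu(k)$, both $BG(k)$ and $BG'$ fibre over $K(\mu(k),2)$, with fibres $B\tilde G(k)$ and $B\tilde G(A)$. Hence $H_*(G(k))\cong H_*(G')$.

The quotient $G(A)/G'$ embeds in $H^1_{\rm fppf}(A,\mu)$, which is an abelian $p$-group. So $H_*(G')\to H_*(G(A))$ is onto. The map (8.1) is therefore onto. It is injective because every finitely generated $k$-subalgebra of $A$ has a $k$-point. This proves (8.1), and with it **Theorem B**. ∎

**Theorem A.** A connected reductive group over $\Omega$ descends to $k$. The composite
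$$H^*_{\text{ét}}(BG_k)\to H^*_{\text{ét}}(BG_\Omega)\to H^*(G(\Omega))\to H^*(G(k))$$
is an isomorphism by [FM]. The first arrow is an isomorphism by invariance of étale cohomology under extension of algebraically closed fields. The last is an isomorphism by (8.1). Hence so is the middle arrow.

For a connected linear algebraic group, dividing by the unipotent radical changes neither side of the conjecture. Indeed, the radical is an iterated extension of copies of $\mathbb G_a$, which is $\Lambda$-acyclic both as a variety and as a discrete group. For a disconnected group, compare the Hochschild–Serre spectral sequences of $G^0\subset G$. ∎

## References

- [BL] A. Beauville, Y. Laszlo, *Conformal blocks and generalized theta functions*, Comm. Math. Phys. 164 (1994).
- [BM] B. Bhatt, A. Mathew, *The arc-topology*, Duke Math. J. 170 (2021); arXiv:1807.04725.
- [CS] A. Caraiani, P. Scholze, *On the generic part of the cohomology of compact unitary Shimura varieties*, Ann. of Math. 186 (2017).
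- [DL] P. Deligne, G. Lusztig, *Representations of reductive groups over finite fields*, Ann. of Math. 103 (1976).
- [DS] V. Drinfeld, C. Simpson, *B-structures on G-bundles and local triviality*, Math. Res. Lett. 2 (1995).
- [F] G. Faltings, *Algebraic loop groups and moduli spaces of bundles*, J. Eur. Math. Soc. 5 (2003).
- [FM] E. Friedlander, G. Mislin, *Cohomology of classifying spaces of complex Lie groups and related discrete groups*, Comment. Math. Helv. 59 (1984).
- [GL] D. Gaitsgory, J. Lurie, *Weil's conjecture for function fields*, full manuscript, math.ias.edu/~lurie/papers/tamagawa.pdf.
- [Ha] G. Harder, *Die Kohomologie S-arithmetischer Gruppen über Funktionenkörpern*, Invent. Math. 42 (1977).
- [He] J. Heinloth, *Uniformization of $\mathcal G$-bundles*, Math. Ann. 347 (2010); arXiv:0711.4450.
- [HN] X. He, S. Nie, *Minimal length elements of extended affine Weyl groups*, Compos. Math. 150 (2014); arXiv:1112.0824.
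- [K1] K. Knudson, *Relative completions and the cohomology of linear groups over local rings*, arXiv preprint, 2001.
- [K2] K. Knudson, *Low dimensional homology of linear groups over Hensel local rings*, arXiv:math/9801098.
- [LS] Y. Laszlo, C. Sorger, *The line bundles on the moduli of parabolic G-bundles over curves and their sections*, Ann. Sci. École Norm. Sup. 30 (1997).
- [LZ] Y. Liu, W. Zheng, *Enhanced six operations and base change theorem for higher Artin stacks*, arXiv:1211.5948.
- [Mi] J. Milnor, *On the homology of Lie groups made discrete*, Comment. Math. Helv. 58 (1983).
- [Mo] F. Morel, *On the Friedlander–Milnor conjecture for groups of small rank*, Current Developments in Mathematics 2010, 45–93.
- [S] A. Suslin, *On the K-theory of algebraically closed fields*, Invent. Math. 73 (1983); *On the K-theory of local fields*, J. Pure Appl. Algebra 34 (1984).
- [SGA1] A. Grothendieck, *Revêtements étales et groupe fondamental*, Lecture Notes in Math. 224.
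- [SW] G. Segal, G. Wilson, *Loop groups and equations of KdV type*, Publ. Math. IHÉS 61 (1985).
- [T] C. Teleman, *Borel–Weil–Bott theory on the moduli stack of G-bundles over a curve*, Invent. Math. 134 (1998).
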